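\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\td}{{\rm td}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\cc}{{\rm c}}
\newcommand{\Kt}{K_{\rm top}}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\ku}{{\mathcal U}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\cong}{\simeq}

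\begin{document}

\title[Isogenies of cubic fourfolds]{Isogenies of cubic fourfolds and the decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that cubic fourfolds which have universally trivial $\CH_0$ but lie on no Hassett divisor exist and are dense in the moduli space. We also show that universal triviality of $\CH_0$ depends only on the transcendental lattice of the cubic, with its Hodge structure, localized at the prime two. In particular, it is an invariant of the Kuznetsov component.

Both results rest on a $2$-integral form of Markman's theorem on the algebraicity of Hodge isometries, combined with Voisin's reduction of the problem to cohomology.
\end{abstract}

\maketitle

A smooth complex projective variety $X$ admits a \emph{decomposition of the diagonal} if $\Delta_X=X\times x+Z$ in the integral Chow ring of $X\times X$, where $x$ is a point and $Z$ is supported on $D\times X$ for a proper closed subset $D\subset X$. This is equivalent to the universal triviality of $\CH_0(X)$ and it holds whenever $X$ is stably rational. A smooth cubic hypersurface of dimension at least two has a unirational parametrization of degree two, so that $2\Delta_X$ always decomposes. Whether the factor two can be removed is well understood for cubic threefolds. By a theorem of Voisin \cite{VoisinCH}, it can be removed exactly when the minimal class of the intermediate Jacobian is algebraic, and Engel, de Gaay Fortman, and Schreieder \cite{EGFS} proved that this fails for the very general cubic threefold.
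\smallskip

Much less is known for a smooth cubic fourfold $X\subset\PP^5$, cf.\ \cite{ACTP}. Here the factor two is visible on the surface $F_L$ of lines meeting a generic line $L\subset X$, the double cover of a quintic surface with $16$ nodes. As shown by Huybrechts \cite{HuyQuintic}, refining work of Izadi and Shen, the primitive cohomology of $X$ is the primitive anti-invariant part of $H^2(F_L,\ZZ)$, with the intersection form multiplied by $-2$. To decompose the diagonal, one needs other surfaces that carry this Hodge structure with a form that is non-degenerate modulo two. Voisin \cite{VoisinCH} proved that the diagonal decomposes when $X$ lies on a Hassett divisor $\kc_d$ with $4\nmid d$, see \cite{Hassett} for the notation and \cite{CT,Odd,TZ} for related results. To our knowledge, all known examples lie on Hassett divisors.
\smallskip

This article answers two questions suggested by this picture. Does a decomposition of the diagonal force the existence of a primitive algebraic class, as rationality does? And is its existence invariant under isogenies of odd degree, as it is for threefolds?

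\subsection{} The answer to the first question is negative. Density always refers to the classical topology.

\begin{thm}\label{thm:dense}
{\rm (i)} The smooth cubic fourfolds $X$ with $H^{2,2}(X,\QQ)_{\rm pr}=0$ that admit a decomposition of the diagonal are dense in the moduli space of cubic fourfolds.
\smallskip

\noindent
{\rm (ii)} Every non-empty Hassett divisor $\kc_d$ with $4\mid d$ contains a dense set of cubic fourfolds that admit a decomposition of the diagonal and lie on no divisor $\kc_{d'}$ with $4\nmid d'$.
\end{thm}

The cubic fourfolds in (i) are irrational by the work of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} and of Gu\'er\'e \cite{Guere}.

\subsection{} In the proof, algebraic classes are replaced by symmetries of the Hodge structure. Throughout, we write $R\coloneqq\ZZ_{(2)}$ for the ring of rational numbers with odd denominator and $\Lambda(X)\coloneqq H^4(X,\ZZ)_{\rm pr}$. An \emph{odd isogeny} between smooth cubic fourfolds $X$ and $X'$ is an isometry of Hodge structures
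$$f\colon\Lambda(X)\otimes R\xrightarrow{\ \sim\ }\Lambda(X')\otimes R.$$

\begin{thm}\label{thm:crit}
Let $\phi$ be an odd isogeny from a smooth cubic fourfold $X$ to itself. Assume that the induced automorphism of $\Lambda(X)\otimes\overline\FF_2$ has at least three distinct eigenvalues of odd algebraic multiplicity. Then $X$ admits a decomposition of the diagonal.
\end{thm}

The reason is that $\phi$ produces an $R$-linear combination of surfaces of lines on $X$ on which the primitive cohomology carries the form associated with $\phi+\phi^{-1}+\tr(\phi)\cdot\id$. This endomorphism takes the place of the scalar $-2$ provided by $F_L$.

\subsection{} The answer to the second question is affirmative. Let $T(X)\subset\Lambda(X)$ denote the transcendental lattice.

\begin{thm}\label{thm:inv}
Let $X$ and $X'$ be smooth cubic fourfolds for which there exists an isometry of Hodge structures $T(X)\otimes R\cong T(X')\otimes R$. Then $X$ admits a decomposition of the diagonal if and only if $X'$ does.
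\end{thm}

A Fourier--Mukai equivalence of Kuznetsov components induces a Hodge isometry of transcendental lattices \cite{AT,HuyK3cat}, so we obtain the following.

\begin{cor}
Of two smooth cubic fourfolds with Fourier--Mukai equivalent Kuznetsov components, either both or neither have universally trivial $\CH_0$.
\end{cor}

All of the above depends on one integrality statement. We denote by $h$ and $h'$ the hyperplane classes and by $[f]\in H^8(X\times X',\QQ)$ the class of an isogeny $f$.

\begin{thm}\label{thm:K}
For every odd isogeny $f$ between smooth cubic fourfolds $X$ and $X'$ there exist a class $\zeta\in K_0(X\times X')$, a unit $u\in R^\times$, and a polynomial $P$ with rational coefficients such that
$$\ch(\zeta)=u\,[f]+P(h,h').$$
\end{thm}

That some non-zero multiple of $[f]$ is algebraic follows from work of Markman \cite{Markman}. The point of the theorem is that $u$ is odd.

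\subsection{} The article is organized as follows. Section \ref{sec:surf} translates the problem into one about endomorphisms of $\Lambda(X)$ that come from surfaces. Theorem \ref{thm:K} is proved in Section \ref{sec:K}. In Section \ref{sec:proofs} we deduce Theorems \ref{thm:crit} and \ref{thm:inv}, and the examples for Theorem \ref{thm:dense} are constructed in Section \ref{sec:ex}.

\subsection{} The two main external ingredients are Voisin's results on the cohomological decomposition of the diagonal \cite{VoisinCH} and Markman's twisted bundles on products of hyperk\"ahler manifolds \cite{Markman}. They are recalled in \ref{sec:Voisin} and \ref{sec:Markman}, and a comparison with earlier work is given in \ref{sec:comp}. We do not decide whether the very general cubic fourfold admits a decomposition of the diagonal, see Remark \ref{rem:vg}, nor whether any of our examples is stably rational.

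\section{Surfaces and the diagonal}\label{sec:surf}

In the following, $X\subset\PP^5$ is a smooth complex cubic fourfold and $\Lambda=\Lambda(X)$. A subscript $R$ or $\QQ$ denotes extension of scalars. Objects attached to a second cubic $X'$ carry a prime.

\subsection{}\label{sec:conv} We recall some standard facts, see \cite{BD} and \cite[Ch.\ 6]{HuyCubics}. The lattice $\Lambda\cong E_8^{\oplus2}\oplus U^{\oplus2}\oplus A_2$ is even, of signature $(20,2)$, and of discriminant three. Hence, $\Lambda_R$ is unimodular and
$$H^\ast(X,R)=\Lambda_R\oplus\bigoplus\nolimits_{i=0}^4R\,h^i.$$
We have $h\cdot\alpha=0$ for all $\alpha\in\Lambda$. The projection onto $\Lambda_R$ is induced by the idempotent
$$\pi\coloneqq\Delta_X-(1/3)\sum\nolimits_{i=0}^4h^i\times h^{4-i}\in\CH^4(X\times X)_R.$$

Let $F$ be the Fano variety of lines, $g$ its Pl\"ucker class, and $F\xleftarrow{\,p\,}\LL\xrightarrow{\,e\,}X$ the universal line. Then $F$ is a hyperk\"ahler fourfold of ${\rm K3}^{[2]}$-type. Its integral cohomology is torsion free and its rational cohomology is generated in degree two. We use $p_\ast e^\ast$ to identify $\Lambda$ with $H^2(F,\ZZ)_{\rm pr}$. The Beauville--Bogomolov--Fujiki form $q$ has discriminant two and satisfies $q(\alpha,\beta)=-(\alpha.\beta)$ on $\Lambda$, as well as $q(g)=6$ and $q(g,H^2(F,\ZZ))=2\ZZ$. The sublattice $\Lambda\oplus\ZZ g\subset H^2(F,\ZZ)$ has index three. For classes of degree two, the Fujiki relation reads
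\begin{equation}\label{eqn:Fuj}
\int_Fa_1a_2a_3a_4=q(a_1,a_2)q(a_3,a_4)+q(a_1,a_3)q(a_2,a_4)+q(a_1,a_4)q(a_2,a_3).
\end{equation}

The class of a linear map $f\colon\Lambda_\QQ\to\Lambda'_\QQ$ is the tensor $[f]=\sum a_i\otimes b_i\in\Lambda_\QQ\otimes\Lambda'_\QQ$ with $f(\alpha)=\sum(a_i.\alpha)\,b_i$. It will be viewed both in $H^8(X\times X',\QQ)$ and in $H^4(F\times F',\QQ)$.

\subsection{}\label{sec:Voisin} By \cite[Thm.\ 1.1 \& 1.4]{VoisinCH}, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $X$ admits a decomposition of the diagonal.
\item[(b)] $[\Delta_X]=[X\times x]+[Z]$ in $H^8(X\times X,\ZZ)$ for a cycle $Z$ supported on some $D\times X$ with $D\subsetneq X$ closed.
\item[(c)] There exist smooth projective surfaces $S_i$, cycles $\Gamma_i\in\CH^3(S_i\times X)$, and integers $n_i$ such that $\sum n_i\,(\Gamma_i^\ast\alpha.\Gamma_i^\ast\beta)=(\alpha.\beta)$ for all $\alpha,\beta\in H^4(X,\ZZ)$.
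\end{enumerate}

Let $I(X)\subset{\rm End}(\Lambda_R)$ be the $R$-module of all $a$ such that $[a]$ is the component in $\Lambda_R\otimes\Lambda_R$ of a cycle $Z\in\CH^4(X\times X)_R$ supported on some $D\times X$ with $D\subsetneq X$ closed.

\begin{lem}\label{lem:I}
The module $I(X)$ is closed under composition. If it contains an automorphism of $\Lambda_R$, then $X$ admits a decomposition of the diagonal.
\end{lem}

\begin{proof}
Let $a$ and $Z$ be as above. Since $h^4$ is represented by a zero-cycle disjoint from $D$, we have $Z_\ast h^4=0$. Hence,
$$Z\circ\pi=Z-(1/3)\sum\nolimits_{i\geq1}h^i\times Z_\ast h^{4-i}$$
is again supported over a proper closed subset of the first factor. This property is preserved under composition on the left with any correspondence. Thus, replacing $Z$ by $\pi\circ Z\circ\pi$, we may assume $[Z]=[a]$. The first assertion follows.

If $a\in I(X)$ is invertible, then $\id\in I(X)$ by the Cayley--Hamilton theorem. As $[\id]=[\pi]$, an odd multiple of $[\Delta_X]-[X\times x]$ is then the class of an integral cycle supported on some $D\times X$. The unirational parametrization of degree two shows the same for twice this class. Therefore, (b) holds.
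\end{proof}

\subsection{}\label{sec:az} Let $S$ be a smooth projective surface and $\Gamma\in\CH^3(S\times X)_R$. Then the endomorphism $a$ of $\Lambda_R$ defined by $(a\alpha.\beta)=(\Gamma^\ast\alpha.\Gamma^\ast\beta)$ is contained in $I(X)$. In particular, for every $z\in\CH^2(F)_R$ the formula
$$(a_z\alpha.\beta)=\int_F[z]\cdot\alpha\cdot\beta$$
defines an element $a_z\in I(X)$.

\begin{proof}
The endomorphism $a$ is induced by $\Gamma\circ{}^t\Gamma$. This cycle is supported on $D\times X$, where $D\subset X$ is the image of the three-dimensional support of $\Gamma$. For the second assertion we may assume that $z$ is an irreducible surface. Then take for $S$ a resolution of it and for $\Gamma$ the pull-back of the universal line.
\end{proof}

For example, $a_z=-2\cdot\id$ for $z=[F_L]$, see \cite{HuyQuintic}.

\subsection{} The cycles needed later will first appear as classes in K-theory. Passing to third Chern classes would cost a factor two, which the next lemma allows us to avoid.

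\begin{lem}\label{lem:KS}
Let $S$ be a smooth projective surface and $\gamma\in K_0(S\times X)$. Then there exists a cycle $\Gamma\in\CH^3(S\times X)_R$ such that $[\Gamma]$ and $\ch(\gamma)$ have the same component in $H^2(S,\QQ)\otimes\Lambda_\QQ$.
\end{lem}

\begin{proof}
We first show that $\CH^2(S\times X)_R$ is generated by exterior products. Let $\Pi$ be the idempotent operator induced by $\Delta_S\times\pi$. For any cycle $z$, the difference $z-\Pi z$ is a combination of exterior products. Subtracting a cycle pulled back from $X$, we see that it suffices to prove $\Pi z=0$ for $z\in\CH^2(S\times X)_R$ with trivial restriction to one fibre $s\times X$.

Such a cycle is homologically trivial on the geometric generic fibre over $S$ and therefore torsion on it \cite{BS}. So, a non-zero multiple of $z$ is the push-forward of a divisor on $C\times X$, where $C\to S$ is a smooth, possibly disconnected, projective curve. Divisors on $C\times X$ are combinations of exterior products with second factor $[X]$ or $h$, and these are annihilated by $\Pi$. Hence, $\Pi z$ is torsion. Now, Bloch's map from the $2$-primary torsion of $\CH^2(S\times X)$ to $H^3(S\times X,\QQ_2/\ZZ_2)$ commutes with correspondences \cite{Bloch} and is injective as a consequence of the Merkurjev--Suslin theorem \cite{CTSS}. By the K\"unneth formula, $\Pi$ annihilates the cohomology of $S\times X$ in degree three. Thus, $\Pi z=\Pi(\Pi z)=0$.

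Clearly, $\CH^0$ and $\CH^1$ of $S\times X$ are generated by exterior products as well. Using the filtration of $K_0$ by codimension of support, we can therefore write
$$\gamma=\sum r_k\,(a_k\boxtimes b_k)+\gamma_0\quad\text{in }K_0(S\times X)_R,$$
with $r_k\in R$, $a_k\in K_0(S)$, $b_k\in K_0(X)$, and $\gamma_0$ supported in codimension at least three. Then $\ch_3(\gamma_0)$ is the class of a cycle $\Gamma_0\in\CH^3(S\times X)_R$. As $\ch_2(b_k)$ and $-\cc_2(b_k)$ have the same primitive part, $\Gamma\coloneqq\Gamma_0-\sum r_k\,\cc_1(a_k)\times\cc_2(b_k)$ has the required property.
\end{proof}

\section{Odd isogenies and K-theory}\label{sec:K}

This section is devoted to the proof of Theorem \ref{thm:K}. We call $X$ \emph{very general} if the Hodge group of $\Lambda_\QQ$ is ${\rm SO}(\Lambda_\QQ)$. This holds outside a countable union of proper analytic subsets of the deformation space, and it is preserved by isogenies. For very general $X$, the Hodge structure $\Lambda_\QQ$ is irreducible and its only endomorphisms are scalars.

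\subsection{}\label{sec:Kneser} Let $Q(v)\coloneqq(v.v)/2$. If $v\in\Lambda$ is primitive and $Q(v)$ is odd, then the reflection
$$\rho_v(x)=x-\frac{(x.v)}{Q(v)}\,v$$
is an isometry of $\Lambda_R$. We need two facts on a non-degenerate quadratic module of rank at least six over a local ring, see \cite[\S4]{Kneser}. Its orthogonal group is generated by reflections, and every isometry between two primitive submodules extends to the whole module.

We call an odd isogeny \emph{elementary of degree $r$} if it is of the form $f=\gamma\circ\rho_v$, where $\gamma\colon\Lambda\to\Lambda'$ is an isometry of lattices, $v\in\Lambda$ is primitive, and $r=|Q(v)|$ is odd.

\subsection{}\label{sec:Markman} Let us recall Markman's construction in dimension four. For a possibly twisted locally free sheaf $\ke$ of rank $n$, the rational class $\kappa(\ke)=\ch(\ke)\exp(-\cc_1(\ke)/n)$ is well defined and depends only on $\PP(\ke)$. We write $\kappa_k(\ke)$ for its part of degree $2k$.

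Let $M$ be a two-dimensional fine moduli space of stable bundles of rank $r\geq2$ on a K3 surface $S$, with universal bundle $\ku$. By Mukai \cite{Mukai}, the K\"unneth component of $\kappa_2(\ku)$ in $H^2\otimes H^2$ defines an isometry $\psi\colon H^2(M,\QQ)\to H^2(S,\QQ)$. The Bridgeland--King--Reid construction turns $\ku$ into a vector bundle $\ku^{[2]}$ of rank $2r^2$ on $M^{[2]}\times S^{[2]}$. Its pull-back to $(M^2\setminus\Delta)\times(S^2\setminus\Delta)$ is
\begin{equation}\label{eqn:BKR}
(\ku_{11}\otimes\ku_{22})\oplus(\ku_{12}\otimes\ku_{21}),
\end{equation}
where $\ku_{ij}$ is the pull-back of $\ku$ from the $i$-th copy of $M$ and the $j$-th copy of $S$.

An isometry $\tilde f\colon H^2(F,\QQ)\to H^2(F',\QQ)$ for manifolds of ${\rm K3}^{[2]}$-type is called \emph{$r$-cyclic} if it is the composition of an integral isometry with the reflection in a primitive class of square $2r$ and divisibility one. For this deformation type, the parallel transport operators are exactly the orientation preserving integral isometries. With this in mind, the result of \cite[\S1 \& \S5]{Markman}, see also the account in \cite{MSYZ}, can be stated as follows.

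\begin{thm}[Markman]\label{thm:Markman}
Let $\tilde f$ be an $r$-cyclic Hodge isometry, $r\geq2$, that maps some K\"ahler class to a K\"ahler class. Then there exists a twisted locally free sheaf $\ke$ on $F\times F'$ such that $(F,F',\tilde f,\PP(\ke))$ is deformation equivalent to $(M^{[2]},S^{[2]},\tilde f_0,\PP(\ku^{[2]}))$, where $M$, $S$, and $\ku$ are as above and $\tilde f_0$ restricts to $\pm\psi$ on $H^2(M,\QQ)$.
\end{thm}

\subsection{} Although the rank of $\ke$ is even, on Fano varieties of lines it yields an untwisted class with odd coefficient.

\begin{prop}\label{prop:xi}
Let $X$ be very general and let $f$ be an elementary odd isogeny of degree $r>1$ from $X$ to $X'$. Then there exists a class $\xi\in K_0(F\times F')$ such that the component of $\ch_2(\xi)$ in $\Lambda_\QQ\otimes\Lambda'_\QQ$ is $\pm r^5\,[f]$.
\end{prop}

\begin{proof}
Write $f=\gamma\circ\rho_v$. As $\Lambda\oplus\ZZ g\subset H^2(F,\ZZ)$ has index three, one of $\pm\gamma$ extends to an integral isometry $H^2(F,\ZZ)\to H^2(F',\ZZ)$ with $g\mapsto g'$. Changing the sign of $f$, we may assume that $\gamma$ does. Extend $f$ to a Hodge isometry $\tilde f$ by $g\mapsto g'$. Since $\Lambda_R$ is unimodular, $v$ has divisibility one in $H^2(F,\ZZ)$. By Eichler's criterion, $v=\varepsilon_1\pm r\varepsilon_2$ for the standard basis of some hyperbolic plane in $H^2(F,\ZZ)$. The reflections in $\varepsilon_1+r\varepsilon_2$ and $\varepsilon_1-r\varepsilon_2$ differ by the integral isometry that is $-\id$ on this plane and $\id$ on its complement. Hence, $\tilde f$ is $r$-cyclic, and Theorem \ref{thm:Markman} provides a twisted sheaf $\ke$ of rank $n=2r^2$.
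\smallskip

We first compute $\kappa_2(\ke)$. Write $\cc_1(\ku)=a+b$ with $a\in H^2(M,\ZZ)$ and $b\in H^2(S,\ZZ)$, and let $2\delta$ and $2\delta'$ be the exceptional divisors of $M^{[2]}$ and $S^{[2]}$. Both summands in (\ref{eqn:BKR}) have first Chern class $r(a_1+a_2+b_1+b_2)$. Therefore,
\begin{equation}\label{eqn:c1}
\cc_1(\ku^{[2]})\in2r(a+b)+\ZZ\delta+\ZZ\delta',
\end{equation}
and $\kappa_2(\ku^{[2]})$ pulls back to $r\sum_{i,j}\kappa_2(\ku_{ij})$. Thus, the map $H^2(M^{[2]},\QQ)\to H^2(S^{[2]},\QQ)$ defined via $q$ by the middle K\"unneth component of $\kappa_2(\ku^{[2]})$ equals $\pm r\tilde f_0$ up to terms involving $\delta$ or $\delta'$. These terms define a map of rank at most two. By deformation, the map defined by $\kappa_2(\ke)$ differs from $\pm r\tilde f$ by a map of rank at most two. This difference is a morphism of Hodge structures, so it vanishes on the irreducible Hodge structure $\Lambda_\QQ$ of dimension $22$. Hence, the component of $\kappa_2(\ke)$ in $\Lambda_\QQ\otimes\Lambda_\QQ'$ is $\pm r\,[f]$.
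\smallskip

Next, we show that the Brauer class of $\ke$ is annihilated by $m\coloneqq r^2$. It is the image in $H^2(F\times F',\ko^\ast)$ of the topological class $w\in H^2(F\times F',\ZZ/n\ZZ)$ of $\PP(\ke)$, and its $m$-th power is the image of the reduction $\bar w\in H^2(F\times F',\ZZ/2\ZZ)$. The class $\bar w$ is constant in families, and for an untwisted bundle it is the reduction of $\cc_1$. The radical of $q$ modulo two is one-dimensional. It is spanned by $\delta$ on $M^{[2]}$ and by $g$ on $F$, and similarly for the second factor. So, (\ref{eqn:c1}) shows that $\bar w$ is a combination of $g$ and $g'$. In particular, its image in $H^2(F\times F',\ko^\ast)$ is trivial.

We may thus assume that $\ke$ is twisted by a cocycle with values in $\mu_m$. Then every Schur functor $\mathbb S_\lambda\ke$ with $|\lambda|=m$ is an ordinary vector bundle, which is algebraic by GAGA. Consider the $m$-th Adams operation
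$$\xi\coloneqq\sum\nolimits_{i=0}^{m-1}(-1)^i\,[\mathbb S_{(m-i,1^i)}\ke]\in K_0(F\times F').$$
It satisfies $\ch_2(\xi)=m^2\kappa_2(\ke)+\cc_1(\xi)^2/(2n)$. Indeed, this is an identity of rational characteristic classes for ${\rm GL}_n/\mu_m$ and so can be checked for ${\rm GL}_n$, where it is standard. As $\cc_1(\xi)$ is a combination of $g$ and $g'$, the assertion follows.
\end{proof}

\subsection{} The class $[f]$ occurs in $\ch_2(\xi)$, whereas the corresponding class on $X\times X'$ has codimension four. Multiplying by $g^2\otimes g'^2$ or by $[F_L]\otimes[F_{L'}]$ and applying the Fano correspondences yields only even multiples of it. Instead, we use that integrality in topological K-theory $\Kt$ constrains the higher terms of $\ch(\xi)$.

\begin{lem}\label{lem:parity}
Let $x,y\in\QQ$. Assume that for every $\beta\in\Lambda$ there exists a class in $\Kt(F)_R$ with $\ch_1=x\,\beta$ and $\ch_2=y\,g\beta$. Then $x,2y\in R$ and $x\equiv2y \pmod{2R}$.
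\end{lem}

\begin{proof}
Choose $\beta_1,\beta_2\in\Lambda$ with $q(\beta_i)=0$ and $q(\beta_1,\beta_2)=1$. After multiplying $x$ and $y$ by an odd integer, we may assume that the corresponding classes $k_1,k_2$ lie in $\Kt(F)$. Then $x\in\ZZ$, and the classes $\cc_2(k_i)=x^2\beta_i^2/2-y\,g\beta_i$ are integral. By (\ref{eqn:Fuj}),
$$\int_F\cc_2(k_1)\,\cc_2(k_2)=\frac{x^4}2+6y^2=\frac{x^4+3(2y)^2}2.$$
This is an integer only if $2y$ is an integer of the same parity as $x$.
\end{proof}

\begin{lem}\label{lem:ABC}
For every $\alpha\in\Lambda$ there exist classes $A_\alpha\in\Kt(F)$ and $C_\alpha\in\Kt(X)$ with $\ch(A_\alpha)=g^2\alpha/6$ and $\ch(C_\alpha)=\alpha$. The class
$$B_\alpha\coloneqq([\ko_F(1)]-[\ko_F])\otimes p_!e^\ast C_\alpha\in\Kt(F)$$
satisfies $\ch(B_\alpha)=g\alpha$.
\end{lem}

\begin{proof}
By (\ref{eqn:Fuj}), the class $g^2\alpha/6$ pairs with $\beta\in H^2(F,\ZZ)$ to $q(\alpha,\beta)$, and so it is integral. As the cohomology is torsion free, it is the leading term of the Chern character of some class in $\Kt(F)$. Since $\td_1(F)=0$, the term of top degree is the index of this class. Hence, it can be removed by subtracting an integral multiple of the class of a point.

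Similarly, choose $C\in\Kt(X)$ with leading term $\alpha$. Subtracting integral multiples of the classes of a line and of a point, we arrange that $C$ and $C\otimes[\ko_H]$ have index zero, where $H$ is a hyperplane section. As $h\alpha=0$, this means $\ch(C)=\alpha$, cf.\ \cite{AT}.

Finally, the relative tangent bundle of $p$ has first Chern class $2e^\ast h-p^\ast g$. Using $h\alpha=0$ once more, the Riemann--Roch formula gives $\ch(p_!e^\ast C_\alpha)=\alpha\cdot g/(\exp(g)-1)$.
\end{proof}

\subsection{}\label{sec:elem} Theorem \ref{thm:K} holds if $X$ is very general and $f$ is elementary.

\begin{proof}
If $f$ is integral, which is the case for $r=1$, then $\pm f$ is induced by an isomorphism $X\cong X'$ by the global Torelli theorem \cite{VoisinGT}, and we take for $\zeta$ the structure sheaf of its graph. So, assume $r>1$ and let $\xi$ be as in Proposition \ref{prop:xi}.

The Hodge group ${\rm SO}(\Lambda_\QQ)$ acts on the ring $H^\ast(F,\QQ)$ and, via $f$, on $H^\ast(F',\QQ)$. It contains $-\id$, which induces an orthogonal eigenspace decomposition $H^\ast(F,\QQ)=H^+\oplus H^-$ with
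$$H^-=\Lambda_\QQ\oplus g\Lambda_\QQ\oplus g^2\Lambda_\QQ\quad\text{and}\quad\td(F)\in H^+,$$
and similarly for $F'$. As $\ch(\xi)$ is invariant under the Hodge group, we can write
$$\ch(\xi)=\eta+[f]\cdot\sum\nolimits_{i,j=0}^2c_{ij}\;g^i\otimes g'^j$$
with $\eta\in H^+\otimes H'^+$ and $c_{ij}\in\QQ$. We know that $c_{00}=\pm r^5$ is odd.

The transform $\Kt(F)\to\Kt(F')$ with kernel $\xi$ acts on Chern characters by $a\mapsto{\rm pr}_{2\ast}(\ch(\xi)\cdot{\rm pr}_1^\ast(a\cdot\td(F)))$. By (\ref{eqn:Fuj}) and $\td_1(F)=0$, the images of $A_\alpha$ and $B_\alpha$ have Chern characters
$$-f(\alpha)\,(c_{00}+c_{01}g'+c_{02}g'^2)\quad\text{and}\quad-6f(\alpha)\,(c_{10}+c_{11}g'+c_{12}g'^2).$$
Since $f(\Lambda_R)=\Lambda'_R$, Lemma \ref{lem:parity} applies to both and shows $c_{00}\equiv2c_{01}$ and $6c_{10}\equiv12c_{11}$ modulo $2R$. Exchanging the roles of $F$ and $F'$ in the first congruence gives $c_{00}\equiv2c_{10}$. Altogether,
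$$12c_{11}\equiv6c_{10}\equiv3c_{00}\equiv1\pmod{2R}.$$

Now define
$$\zeta\coloneqq(e\times e')_!(p\times p')^\ast\Bigl(\xi\otimes\bigl(([\ko_F(1)]-[\ko_F])\boxtimes([\ko_{F'}(1)]-[\ko_{F'}])\bigr)\Bigr).$$
As $X$ is very general, the Hodge classes on $X\times X'$ are spanned by $[f]$ and the monomials in $h$ and $h'$. Hence, $\ch(\zeta)=u\,[f]+P(h,h')$ for some $u\in\QQ$. For $\alpha\in\Lambda$ and $\beta\in\Lambda'$, the Riemann--Roch formula and the projection formula give
$$u\,(f(\alpha).\beta)=\chi\bigl(\zeta\otimes(C_\alpha\boxtimes C'_\beta)\bigr)=\chi\bigl(\xi\otimes(B_\alpha\boxtimes B'_\beta)\bigr)=36\,c_{11}\,(f(\alpha).\beta).$$
Thus, $u=3\cdot12c_{11}\in R^\times$.
\end{proof}

\subsection{} We can now complete the proof of Theorem \ref{thm:K}.

Assume first that $X$ is very general. Choose an isometry of lattices $\gamma\colon\Lambda'\to\Lambda$ and write $\gamma\circ f=\rho_{v_k}\circ\cdots\circ\rho_{v_1}$ with all $Q(v_i)$ odd, see \ref{sec:Kneser}. Transport the Hodge structure of $X$ by $\rho_{v_i}\circ\cdots\circ\rho_{v_1}$. The resulting Hodge structure on $\Lambda$ has no non-zero Hodge classes. By the description of the image of the period map due to Laza \cite{Laza} and Looijenga \cite{Loo}, it is therefore that of a smooth cubic fourfold, which is again very general. Hence, $f$ is integral or a composition of elementary odd isogenies between very general cubics. Now observe that if $\zeta_1$ and $\zeta_2$ are as in the theorem for $f_1$ and $f_2$, with units $u_1$ and $u_2$, then their convolution is as in the theorem for $f_2\circ f_1$, with unit $u_1u_2$. Indeed, the Todd class of a cubic is a polynomial in $h$, and $h\cdot\Lambda=0$. So, the assertion follows from \ref{sec:elem}.
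\smallskip

Let now $X$ be arbitrary. By the local Torelli theorem, $f$ identifies the local deformation spaces of $X$ and $X'$. We obtain families of cubics $X_t$ and $X'_t$ over a ball $\mathbb B$, with central fibres $X$ and $X'$, along which $f$ remains an odd isogeny. For very general $t$ there is a class $\zeta_t=\sum n_j\,[\ko_{W_j}]$ as required, where the $W_j\subset X_t\times X_t'$ are subvarieties. The relative Hilbert scheme has countably many connected components. Each is proper over $\mathbb B$, and $\ch(\ko_W)$ is constant along it. So, every very general $t$ lies in one of countably many closed analytic subsets of $\mathbb B$, over each point of which the assertion holds. By Baire's theorem, one of these subsets is all of $\mathbb B$.\qed

\section{Isogenies and the diagonal}\label{sec:proofs}

We now combine the two previous sections to prove Theorems \ref{thm:crit} and \ref{thm:inv}.

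\subsection{} The surfaces that replace $F_L$ are obtained by restricting a correspondence to the diagonal of $F\times F$.

\begin{prop}\label{prop:trace}
Let $\phi$ be an odd isogeny from $X$ to itself. Then there exists a cycle $z\in\CH^2(F)_R$ with
$$a_z=\phi+\phi^{-1}+\tr(\phi)\cdot\id.$$
In particular, this endomorphism is contained in $I(X)$.
\end{prop}

\begin{proof}
Let $\zeta$ be as in Theorem \ref{thm:K} and put $\theta\coloneqq(p\times p)_!(e\times e)^\ast\zeta\in K_0(F\times F)$. By the Riemann--Roch formula, the summand $u\,[\phi]$ of $\ch(\zeta)$ contributes to $\ch(\theta)$ the class $u\,[\phi]\in H^4(F\times F,\QQ)$ and terms of higher degree. The summand $P(h,h')$ contributes a polynomial in the Chern classes of the tautological bundles on the two factors. Hence, the component of $\cc_2(\theta)$ in $H^2\otimes H^2$ is
$$-u\,[\phi]+b\;g\otimes g$$
for some $b\in\QQ$. Since $\cc_2(\theta)$ is integral and $H^2(F,R)=\Lambda_R\oplus Rg$, we have $b\in R$. The two other K\"unneth components are pull-backs of the restrictions of $\cc_2(\theta)$ to fibres of the two projections, and so are classes of integral cycles. Therefore, $[\phi]$ is the class of a cycle in $\CH^2(F\times F)_R$.

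Let $z$ be its restriction to the diagonal. If $[\phi]=\sum a_i\otimes b_i$, then $[z]=\sum a_ib_i$ and $\tr(\phi)=\sum(a_i.b_i)$. So, (\ref{eqn:Fuj}) gives
$$\int_F[z]\cdot\alpha\cdot\beta=\tr(\phi)\,(\alpha.\beta)+(\phi(\alpha).\beta)+(\alpha.\phi(\beta))$$
for all $\alpha,\beta\in\Lambda$. As the adjoint of $\phi$ is $\phi^{-1}$, this is the first assertion. The second follows from \ref{sec:az}.
\end{proof}

\subsection{} We prove Theorem \ref{thm:crit}. Applied to the powers of $\phi$, the proposition shows
$$t_k\coloneqq\phi^k+\phi^{-k}+\tr(\phi^k)\cdot\id\in I(X)\quad\text{for all }k\geq1.$$
Let $\bar t_k$ be their images in the finite commutative ring $\FF_2[\bar\phi]\subset{\rm End}(\Lambda/2\Lambda)$. Suppose that all $\bar t_k$ lie in one maximal ideal. Then some eigenvalue $\lambda\in\overline\FF_2^{\,\times}$ of $\bar\phi$ satisfies
$$\lambda^k+\lambda^{-k}+\sum\nolimits_\mu m_\mu\,\mu^k=0\quad\text{for all }k\geq1,$$
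where $m_\mu$ is the multiplicity of the eigenvalue $\mu$. By the linear independence of characters, $m_\mu$ is even for all $\mu\ne\lambda^{\pm1}$. This contradicts the assumption.

Each $\bar t_k$ has a positive power $\epsilon_k$ which is idempotent, and only finitely many such idempotents occur. By the above, the idempotent $\prod(1-\epsilon_k)$ is contained in every maximal ideal, and so it is zero. Expanding the product, we find that $1$ is a polynomial without constant term in the $\bar t_k$. Since $I(X)$ is closed under composition, it contains an element congruent to $\id$ modulo two. Such an element is an automorphism of $\Lambda_R$, and we conclude by Lemma \ref{lem:I}.\qed

\subsection{} We prove Theorem \ref{thm:inv}. By \ref{sec:Kneser}, the given isometry of transcendental lattices extends to an isometry $f\colon\Lambda_R\to\Lambda'_R$. The orthogonal complements of the transcendental lattices are of type $(2,2)$, so $f$ is an odd isogeny. Let $\zeta$ and $u$ be as in Theorem \ref{thm:K}.

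Assume that $X$ admits a decomposition of the diagonal and let $S_i$, $\Gamma_i$, and $n_i$ be as in \ref{sec:Voisin} (c). Choose $\gamma_i\in K_0(S_i\times X)$ with $\ch_3(\gamma_i)=[\Gamma_i]$ and let $\gamma_i'\in K_0(S_i\times X')$ be its convolution with $\zeta$. Since $h\cdot\Lambda=0$, the component of $\ch(\gamma_i')$ in $H^2(S_i,\QQ)\otimes\Lambda'_\QQ$ is the image under $u\,(\id\otimes f)$ of the corresponding component of $[\Gamma_i]$. Lemma \ref{lem:KS} then provides cycles $\Gamma_i'\in\CH^3(S_i\times X')_R$ with
$$\Gamma_i'^{\,\ast}(f(\alpha))=u\,\Gamma_i^\ast\alpha\quad\text{in }H^2(S_i,\QQ)$$
for all $\alpha\in\Lambda_R$. Hence, $\sum n_i\,(\Gamma_i'^{\,\ast}\alpha'.\Gamma_i'^{\,\ast}\beta')=u^2\,(\alpha'.\beta')$ for all $\alpha',\beta'\in\Lambda'_R$. By \ref{sec:az}, this shows $u^2\cdot\id\in I(X')$, and Lemma \ref{lem:I} applies. The converse follows by symmetry.\qed

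\begin{remark}\label{rem:vg}
For very general $X$, surfaces of lines cannot produce a decomposition of the diagonal in this way. In that case the Hodge classes in $H^4(F,\QQ)$ form a plane. The classes $g^2$ and $[F_L]$ satisfy $g^4=108$, $g^2\cdot[F_L]=21$, and $[F_L]^2=5$, see \cite[Ch.\ 6]{HuyCubics}. Their Gram determinant $99$ is odd, so they generate the Hodge classes in $H^4(F,R)$. They define the endomorphisms $-6\cdot\id$ and $-2\cdot\id$. Hence, every $a_z$ is divisible by two.
\end{remark}

\subsection{}\label{sec:comp} For K3 surfaces, the algebraicity of rational Hodge isometries is due to Buskin \cite{Buskin}, and Huybrechts \cite{HuyIsog} lifted them to isomorphisms of rational Chow motives. The reduction to reflections in Section \ref{sec:K} follows these papers and \cite{Markman}. For cubic fourfolds with Fourier--Mukai equivalent Kuznetsov components, Fu and Vial \cite{FV} constructed an isomorphism of rational Chow motives. The statements just quoted have rational coefficients, with which the diagonal of a cubic always decomposes.

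The model for Theorem \ref{thm:inv} is Voisin's use of isogenies of odd degree for intermediate Jacobians of cubic threefolds \cite{VoisinCH}. Relations between the diagonal of a cubic fourfold and integral cycles on $F\times F$ were studied by Shen \cite{Shen}. Note that Theorem \ref{thm:K} is a statement in K-theory. We do not know whether an odd multiple of $[f]$ is always the class of a cycle in $\CH^4(X\times X')$, see \cite{Problems} for a question of this kind.

\section{Cubic fourfolds with complex multiplication}\label{sec:ex}

It remains to find cubic fourfolds to which Theorem \ref{thm:crit} applies. Their periods will be eigenlines of isometries with prescribed reductions. Quadratic spaces over finite fields are always obtained by reducing the form $Q$.

\subsection{}\label{sec:finite} Let $\ell$ be a prime and let $V$ be the non-split non-degenerate quadratic space of dimension $2k\geq6$ over $\FF_\ell$. Then some product of an even number of reflections of $V$ has irreducible characteristic polynomial.

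\begin{proof}
The space $V$ is isometric to $\FF_{\ell^{2k}}$ with the form $x\mapsto{\rm Tr}_{\FF_{\ell^k}/\FF_\ell}(x^{\ell^k+1})$. Multiplication by an element $\lambda$ of order $\ell^k+1$ is an isometry. As proper subfields have at most $\ell^k$ elements, $\lambda$ generates $\FF_{\ell^{2k}}$, and so the characteristic polynomial is irreducible. By \ref{sec:Kneser}, every isometry is a product of reflections. For odd $\ell$ our isometry has determinant one, and for $\ell=2$ it has odd order and is therefore a square. In both cases, the number of reflections can be taken to be even.
\end{proof}

\subsection{} We identify the primitive cohomology of small deformations of a cubic $X_0$ with $\Lambda=\Lambda(X_0)$.

\begin{lem}\label{lem:approx}
Let $A\subset\Lambda$ be a sublattice of Hodge classes on $X_0$ and put $N\coloneqq A^\perp$. For each $\ell$ in a finite set of primes containing $2$, let $\phi_\ell$ be a product of a positive even number of reflections of $\Lambda/\ell\Lambda$ in anisotropic vectors of $N/\ell N$. Then there exist arbitrarily small deformations $X$ of $X_0$ on which $A$ consists of Hodge classes and which admit an odd isogeny $\phi$ from $X$ to itself that fixes $A$ and, for each $\ell$, is $\ell$-integral with reduction $\phi_\ell$.
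\end{lem}

\begin{proof}
Consider the negative definite plane in $N_\RR$ whose complexification is $H^{3,1}(X_0)\oplus H^{1,3}(X_0)$. Let $\phi_\infty=\rho_{w_1}\circ\rho_{w_2}$, with $w_1,w_2$ in this plane, be the rotation that has $H^{3,1}(X_0)$ as the eigenline for the simple eigenvalue $\sqrt{-1}$. Inserting squares of reflections, we may assume that $\phi_\infty$ and all $\phi_\ell$ are written as products of the same number $s$ of reflections, in vectors $w_1,\ldots,w_s\in N_\RR$ and $v_{\ell,1},\ldots,v_{\ell,s}\in N/\ell N$, respectively.

Choose $v_i\in N$ with $v_i\equiv v_{\ell,i}$ modulo $\ell$ for all $\ell$ and such that the line $\RR v_i$ is close to $\RR w_i$. Then $\phi\coloneqq\rho_{v_1}\circ\cdots\circ\rho_{v_s}$ fixes $A$, has the required reductions, and is close to $\phi_\infty$. So, it has an eigenline $\CC\sigma\subset N_\CC$ close to $H^{3,1}(X_0)$ with eigenvalue close to $\sqrt{-1}$. As the square of this eigenvalue is different from one, $(\sigma.\sigma)=0$. By the local Torelli theorem, $\CC\sigma=H^{3,1}(X)$ for a small deformation $X$ of $X_0$. The rational isometry $\phi$ preserves $\CC\sigma$ and is therefore a morphism of Hodge structures.
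\end{proof}

\subsection{} We prove Theorem \ref{thm:dense} (i). Let $X_0$ be any smooth cubic fourfold. The space $\Lambda/2\Lambda$ is non-split, since $E_8$ and $U$ are split modulo two and $A_2$ is not. By \ref{sec:finite} and Lemma \ref{lem:approx} with $A=0$, there exist cubics $X$ arbitrarily close to $X_0$ with an odd isogeny $\phi$ whose characteristic polynomial is irreducible modulo two. In particular, the reduction of $\phi$ has $22$ distinct eigenvalues, and so $X$ admits a decomposition of the diagonal by Theorem \ref{thm:crit}. The characteristic polynomial is also irreducible over $\QQ$. Hence, the proper $\phi$-invariant subspace $H^{2,2}(X,\QQ)_{\rm pr}\subset\Lambda_\QQ$ is zero.\qed

\subsection{} Finally, we prove Theorem \ref{thm:dense} (ii). Recall from \cite{Hassett} that a primitive vector $v\in\Lambda$ of type $(2,2)$ places the cubic on a divisor $\kc_d$ with $d=3\,(v.v)$ or $d=(v.v)/3$, and that all Hassett divisors through the cubic arise in this way. Thus, $4\mid d$ if and only if $Q(v)$ is even.

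Let $X_0\in\kc_d$ with $4\mid d$ and let $v$ be a corresponding vector. Fix a prime $\ell\nmid6d$. We can choose $w\in\Lambda$ subject to the following three independent conditions:
\begin{enumerate}
\item[(a)] Modulo two, $v$ and $w$ span a plane $\bar A$ on which $Q$ vanishes.
\item[(b)] Modulo $\ell$, they span a non-degenerate plane with non-split orthogonal complement.
\item[(c)] The line $\RR w$ is close to a real line of type $(2,2)$ orthogonal to $v$.
\end{enumerate}
Put $A\coloneqq\ZZ v+\ZZ w$ and $N\coloneqq A^\perp$. By (c), we may assume after a small deformation of $X_0$ inside $\kc_d$ that $A$ consists of Hodge classes.

By (a), we have $N/2N=\bar A^\perp$, and $\bar A^\perp/\bar A$ is non-split of dimension $18$. Apply \ref{sec:finite} to this quotient and lift the reflection vectors to $\bar A^\perp$. The resulting isometry $\phi_2$ of $\Lambda/2\Lambda$ is the identity on $\bar A$ and on $(\Lambda/2\Lambda)/\bar A^\perp$. So, it has $18$ eigenvalues of multiplicity one. By (b) and \ref{sec:finite}, we can also choose $\phi_\ell$ with irreducible characteristic polynomial on $N/\ell N$.

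Lemma \ref{lem:approx} now yields cubics $X\in\kc_d$ arbitrarily close to $X_0$, together with an odd isogeny $\phi$ reducing to $\phi_2$ and $\phi_\ell$. By Theorem \ref{thm:crit}, they admit a decomposition of the diagonal. Moreover, $\phi$ acts irreducibly on $N_\QQ$, and hence $H^{2,2}(X,\QQ)_{\rm pr}=A_\QQ$. By (a), the submodule $A_R\subset\Lambda_R$ is saturated and $Q$ takes only even values on it. Therefore, every Hassett divisor through $X$ has discriminant divisible by four.\qed

\end{document}
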